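# The Duffin–Schaeffer conjecture over number fields, with square-root error up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Duffin–Schaeffer conjecture for the approximation of complex numbers by Gaussian rationals, and more generally over every number field, with an arbitrary approximating function at each infinite place. If the field has $r$ infinite places and $\Psi$ is the expected number of approximations, then almost every point has $\Psi+O(\Psi^{1/2}(\log\Psi)^{r+2+\varepsilon})$ approximations. This is new even over $\mathbb Q$, where it improves the error term $\Psi^{1/2+\varepsilon}$ of Koukoulopoulos, Maynard and Yang. We deduce zero–full laws for the Hausdorff measures of the set of $\psi$-approximable complex numbers, with no monotonicity assumption.

## 1. Introduction

For nonincreasing $\psi$, He and Xiong [HX] found the Hausdorff dimension of the set of complex numbers $x$ such that $|x-a/q|\le\psi(|q|)$ for infinitely many Gaussian integers $a,q$. The underlying problem is to decide, for an arbitrary approximating function, how large this set is and how many approximations a typical point has. For real numbers this is the problem of Duffin and Schaeffer [DS]. We treat it over every number field.

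### Setting

We use the framework of Palmer [P1]. Let $K$ be a number field of degree $n$, with ring of integers $\mathcal O$ and $r$ infinite places $\tau$. Embed $K$ in $K_\infty=\prod_\tau K_\tau$, and normalize Lebesgue measure so that $K_\infty/\mathcal O$ has volume $1$. The *denominator* of $\xi\in K$ is the ideal $\operatorname{den}\xi=\{q\in\mathcal O:q\xi\in\mathcal O\}$. Exactly $\varphi(\mathfrak n)=\#(\mathcal O/\mathfrak n)^\times$ classes of $K/\mathcal O$ have denominator $\mathfrak n$. For $\rho\in[0,\infty)^r$ put
$$B(\rho)=\{x\in K_\infty:\ |x_\tau|\le\rho_\tau\text{ for all }\tau\}.$$

Assign to every nonzero ideal $\mathfrak n$ an arbitrary vector $\rho(\mathfrak n)\in[0,\infty)^r$. Call $\xi\in K$ an *approximation* to $x\in K_\infty$ if $x-\xi\in B(\rho(\operatorname{den}\xi))$. For a finite set $\mathcal N$ of ideals, let $Z_{\mathcal N}(x)$ count the approximations to $x$ with denominator in $\mathcal N$. Its mean over $K_\infty/\mathcal O$ is
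$$\Psi_{\mathcal N}=\sum_{\mathfrak n\in\mathcal N}\varphi(\mathfrak n)\operatorname{vol}B(\rho(\mathfrak n)).$$
When $\mathcal N$ consists of all ideals of norm at most $Q$, we write $Z(x;Q)$ and $\Psi(Q)$. The Duffin–Schaeffer conjecture for $K$ asserts that almost every $x$ has infinitely many approximations whenever $\Psi(Q)\to\infty$.

### Previous results

For $K=\mathbb Q$ the conjecture was proved by Koukoulopoulos and Maynard [KM]. Aistleitner, Borda and Hauke [ABH] showed that $Z(x;Q)\sim\Psi(Q)$ almost everywhere. Hauke-Treuer, Vazquez and Walker [HVW] simplified the proof and improved the error term. The best known bounds are those of Koukoulopoulos, Maynard and Yang [KMY]: variance $O(\Psi+\Psi^{1+\varepsilon})$ and almost sure error $O(\Psi^{1/2+\varepsilon})$. See [Va] for another proof and [OR] for simultaneous approximation.

For $K\ne\mathbb Q$, Khintchine-type theorems go back to Cantor [Ca] and Sullivan [Su]. Nakada and Wagner [NW], for imaginary quadratic fields, and Palmer [P1], in general, proved analogues of Duffin and Schaeffer's partial result. These need an extra hypothesis on the average size of $\varphi(\mathfrak n)/\mathrm N\mathfrak n$. Chen [Ch] and Palmer [P2] proved analogues of Vaaler's theorem, which need a decay hypothesis on $\rho$. To my knowledge the conjecture was open for every $K\neq\mathbb Q$, including $\mathbb Q(i)$.

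### New results

**Theorem 1.** *For every number field $K$, every $\varepsilon>0$, every $\rho$ and every finite $\mathcal N$,*
$$\int_{K_\infty/\mathcal O}\bigl(Z_{\mathcal N}(x)-\Psi_{\mathcal N}\bigr)^2dx\ll_{K,\varepsilon}\Psi_{\mathcal N}\,\bigl(\log(\Psi_{\mathcal N}+2)\bigr)^{2r+1+\varepsilon}.$$

**Theorem 2.** *The Duffin–Schaeffer conjecture holds over every number field. More precisely, if $\Psi(Q)$ is bounded, then almost every $x$ has finitely many approximations. If $\Psi(Q)\to\infty$, then for almost every $x$ and every $\varepsilon>0$,*
$$Z(x;Q)=\Psi(Q)+O\Bigl(\Psi(Q)^{1/2}(\log\Psi(Q))^{r+2+\varepsilon}\Bigr)\qquad(Q\to\infty).$$

For $\mathbb Q$ and for imaginary quadratic fields the error is $\Psi^{1/2}(\log\Psi)^{3+\varepsilon}$. For comparison, Schmidt's error term in Khintchine's theorem, which assumes monotonicity, is $\Psi^{1/2}(\log\Psi)^{2+\varepsilon}$ [Ha, Theorem 4.1].

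We do not claim that our power of the logarithm is optimal, but some unbounded factor is needed. Over $\mathbb Q$, take $\rho(4^j)=\frac12 4^{-j}$ for $j\ge1$ and $\rho=0$ otherwise. Up to a null set, $x$ has an approximation with denominator $4^j$ exactly when its binary digits in positions $2j$ and $2j+1$ differ. The law of the iterated logarithm then gives errors of size $(\Psi\log\log\Psi)^{1/2}$.

Now let $K$ be imaginary quadratic and let $\psi:\mathcal O\setminus\{0\}\to[0,\infty)$. Let $W(\psi)$ be the set of $x\in\mathbb C$ such that $|x-a/q|\le\psi(q)$ for infinitely many pairs $(a,q)\in\mathcal O\times(\mathcal O\setminus\{0\})$. Define $W'(\psi)$ in the same way, requiring also $a\mathcal O+q\mathcal O=\mathcal O$. Say that a set $W$ has *full* $\mathcal H^s$-measure if $\mathcal H^s(W\cap B)=\mathcal H^s(B)$ for every disc $B$.

**Corollary 3.** *Suppose $\psi(q)\to0$ as $|q|\to\infty$, and let $0<s\le2$. The sets $W'(\psi)$ and $W(\psi)$ have zero or full $\mathcal H^s$-measure according as the respective series*
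$$\sum_{q\neq0}\varphi(q\mathcal O)\,\psi(q)^s\qquad\text{and}\qquad\sum_{\mathfrak n}\varphi(\mathfrak n)\max_{0\ne q\in\mathfrak n}\psi(q)^s$$
*converge or diverge.*

For $s=2$ the statement about $W(\psi)$ is the complex analogue of Catlin's conjecture. The corollary also determines $\dim_H W(\psi)$, which removes the monotonicity assumption from the Hausdorff dimension statement of [HX, Theorem 1.2].

### Method

We split each denominator into its small and large prime factors, at a threshold $z$ that is a power of $\Psi$. We work in $\ell^p$ with $2-p\asymp1/\log z$.

For the large primes we prove a bilinear inequality with a bounded constant (Section 3). Its proof adapts the minimal-counterexample method of Green and Walker [GW] and of [HVW], which grew out of [KM].

The main new idea concerns the small primes. Estimating correlations one pair at a time leads to GCD sums, which can exceed every power of the logarithm [BS]. We keep the signs instead. On the Fourier side the small primes then act through the matrix of Ramanujan sums, which is an isometry. We show that a suitably weighted version of this matrix is still bounded from $\ell^p$ to $\ell^2$ (Section 4).

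Section 5 treats the infinite places. Section 6 combines the three estimates, separating generic from non-generic pairs of denominators in the spirit of [KMY]. None of the results quoted above is used in the proofs.

## 2. Notation and two lemmas

Ideals are nonzero, and integral unless called fractional. We write $(\mathfrak a,\mathfrak b)$ for the gcd, $[\mathfrak a,\mathfrak b]$ for the lcm, $\mu$ for the Möbius function and $\mathfrak D$ for the different. The letter $\mathfrak p$ denotes a prime ideal, and $e(t)=e^{2\pi it}$.

For $x\in K_\infty$ or $x\in(0,\infty)^r$, put $\mathrm Nx=\prod_\tau|x_\tau|^{[K_\tau:\mathbb R]}$. Operations on such vectors are coordinatewise, and $\mathbf 1=(1,\dots,1)$. A fractional ideal $\mathfrak b$ is a lattice of covolume $\mathrm N\mathfrak b$.

Fix $0<\varepsilon<1$. A constant $A\ge1$, depending only on $K$, will be chosen in Section 3. For a parameter $z$ put
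$$\theta=\frac A{\log z},\qquad \frac1p=\frac12+\theta,\qquad \sigma=\frac12-\theta=1-\frac1p .$$
We always assume $z\ge z_{\min}$, where $z_{\min}\ge16$ is so large that $\theta\le\varepsilon/(18n)$. In Sections 2 and 3, implied constants depend only on $K$ unless indicated otherwise, and in particular not on $A$. Afterwards they may depend on $K$, $A$ and $\varepsilon$.

Let $\mathcal S$ be the set of ideals whose prime factors all have norm $\le z$. Let $\mathcal R$ be the set of ideals whose prime factors all have norm $>z$. We use the fact that there are $\asymp x$ ideals of norm at most $x$, for $x\ge1$, and Mertens' estimates for $K$ [Ro]:
$$V:=\prod_{\mathrm N\mathfrak p\le z}\Bigl(1-\frac1{\mathrm N\mathfrak p}\Bigr)\asymp\frac1{\log z},\qquad\sum_{\mathrm N\mathfrak p\le z}\frac{\log\mathrm N\mathfrak p}{\mathrm N\mathfrak p}\ll\log z.\tag{2.1}$$
Also, uniformly in $X>0$,
$$\sum_{\mathfrak v\in\mathcal R,\ X\le\mathrm N\mathfrak v<zX}\frac1{\mathrm N\mathfrak v}\ll1.\tag{2.2}$$
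To see this, multiply the sum by $\sum_{\mathrm N\mathfrak a\le z}1/\mathrm N\mathfrak a\gg\log z$. The products $\mathfrak{av}$ are distinct and have norm in $[X,z^2X)$, so the result is $O(\log z)$.

**Lemma 2.1.** *Let $\mathfrak b$ be a fractional ideal, $\rho\in(0,\infty)^r$ and $Y=\mathrm N\rho/\mathrm N\mathfrak b$.*

(a) *The box $B(\rho)$ contains $O(Y)$ nonzero points of $\mathfrak b$.*

(b) *Let $\Phi$ be supported in $B(3\cdot\mathbf 1)$, bounded by $1$, and $L$-Lipschitz with $L\ge1$. For $0\le\kappa\le1/n$,*
$$\sum_{0\ne h\in\mathfrak b}\Phi(h/\rho)-Y\int\Phi\ll Y\,(L^n/Y)^\kappa.$$

*Proof.* The lattice $Y^{1/n}\rho^{-1}\mathfrak b$ has covolume $1$. Each of its nonzero points $\gamma$ has $\mathrm N\gamma\ge1$, and hence $\max_\tau|\gamma_\tau|\ge1$. By Minkowski's second theorem it has a fundamental cell of diameter $O(1)$. So $B(Y^{1/n}\mathbf 1)$ contains no nonzero lattice point if $Y<1$, and $O(Y)$ lattice points otherwise. This proves (a).

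By (a), the left side of (b) is $O(Y)$. If $Y\ge1$, comparing the sum with the integral on each of $O(Y)$ cells gives $O(LY^{1-1/n})$. Thus the left side is $O(Y\min(1,LY^{-1/n}))$, which implies (b). ∎

**Lemma 2.2.** *Let $q\ge2$, $\lambda=\min(1,\theta\log q)$ and $\frac14\le s\le\frac12$. Let $a=(a_i)_{i\ge0}$ be a complex sequence with $\|a\|_p=1$, and put $\delta=1-\max_i|a_i|^p$. If*
$$1-\|a\|_2^2\le C\lambda\,q^{-s}\delta^{1-s},$$
*then $\delta\ll_C1/q$.*

*Proof.* We may assume $q\delta>1$. Apart from one largest entry, every entry satisfies $|a_i|^p\le\min(\delta,\frac12)$. Since $|a_i|^2=(|a_i|^p)^{1+2\theta}$,
$$\delta\bigl(1-\min(\delta,\tfrac12)^{2\theta}\bigr)\le1-\|a\|_2^2\le C\lambda\delta\,(q\delta)^{-1/4}.$$
If $\delta\le q^{-1/2}$, the left side is at least $\delta(1-q^{-\theta})\ge\lambda\delta/2$, so $q\delta\le(2C)^4$. Otherwise the left side is at least $\theta\delta/2$, so $q^{1/8}<(q\delta)^{1/4}\le2C\log q$. Then $q\ll_C1$, and the conclusion follows from $\delta\le1$. ∎

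## 3. The large primes

**Proposition 3.1.** *If $A$ is sufficiently large in terms of $K$, then for all $X>0$ and all finitely supported $x,y:\mathcal R\to[0,\infty)$,*
$$\Lambda:=\sum_{\substack{\mathfrak v,\mathfrak w\in\mathcal R\\X\le\mathrm N[\mathfrak v,\mathfrak w]<zX}}x(\mathfrak v)\,y(\mathfrak w)\left(\frac{\varphi(\mathfrak v)\varphi(\mathfrak w)}{(\mathrm N[\mathfrak v,\mathfrak w])^2}\right)^{\sigma}\ll\|x\|_p\|y\|_p.$$

*Proof.* **Step 1: centred pairs.** Fix $\mathfrak c\in\mathcal R$. Call $(\mathfrak v,\mathfrak w)$ *$\mathfrak c$-centred* if, at every prime, at least one of $\mathfrak v,\mathfrak w$ has the same valuation as $\mathfrak c$.

Write $\mathfrak v=(\mathfrak v,\mathfrak c)\,\mathfrak v^\sharp$. For a centred pair we have $[\mathfrak v,\mathfrak w]=\mathfrak c\,\mathfrak v^\sharp\mathfrak w^\sharp$. The kernel in $\Lambda$ therefore equals $g(\mathfrak v)^\sigma g(\mathfrak w)^\sigma$, where
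$$g(\mathfrak v)=\frac{\varphi(\mathfrak v)}{\mathrm N\mathfrak c\,(\mathrm N\mathfrak v^\sharp)^2}\le\frac{\varphi((\mathfrak v,\mathfrak c))}{\mathrm N\mathfrak c}\cdot\frac1{\mathrm N\mathfrak v^\sharp}.$$
Let $\mathcal R_i=\{\mathfrak v\in\mathcal R:z^i\le\mathrm N\mathfrak v^\sharp<z^{i+1}\}$. By (2.2) and the identity $\sum_{\mathfrak d\mid\mathfrak c}\varphi(\mathfrak d)=\mathrm N\mathfrak c$, we have $\sum_{\mathcal R_i}g\ll1$. Hölder's inequality gives $\sum_{\mathcal R_i}xg^\sigma\ll\|x1_{\mathcal R_i}\|_p$, and likewise for $y$.

For centred pairs in $\mathcal R_i\times\mathcal R_j$, the condition on $\mathrm N[\mathfrak v,\mathfrak w]$ allows at most three values of $i+j$. By Cauchy–Schwarz and $p\le2$, the centred pairs contribute at most $C_0\|x\|_p\|y\|_p$ to $\Lambda$. Here $C_0\ge1$ depends only on $K$.

**Step 2: induction.** We prove $\Lambda\le2C_0\|x\|_p\|y\|_p$, for all $X$, by induction on the size of the set $\mathcal P$ of primes dividing some ideal in the support of $x$ or $y$. The case $\mathcal P=\emptyset$ is trivial. For the inductive step, suppose for a contradiction that $\|x\|_p=\|y\|_p=1$ and $\Lambda>2C_0$.

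Fix $\mathfrak p\in\mathcal P$, of norm $q>z$. Let $a_i$ and $b_i$ be the $\ell^p$ norms of the restrictions of $x$ and $y$ to the ideals of valuation $i$ at $\mathfrak p$. Thus $\|a\|_p=\|b\|_p=1$.

Consider the pairs with valuations $(i,j)$ at $\mathfrak p$. The factor of the kernel at $\mathfrak p$ is at most $M_{ij}:=q^{-\sigma|i-j|}$. Remove $\mathfrak p$ and apply the inductive hypothesis with $X/q^{\max(i,j)}$ in place of $X$. This shows that these pairs contribute at most
$$2C_0M_{ij}a_ib_j.\tag{3.1}$$
Hence $\langle Ma,b\rangle>1$.

The matrix $M$ is positive definite, being the Toeplitz matrix of a Poisson kernel. Also $\|M-I\|_{2\to2}\le4q^{-\sigma}$. By Cauchy–Schwarz for $M$ and symmetry, we may assume $\langle Ma,a\rangle>1$.

Let $a_k$ be a largest entry of $a$. Let a dash denote the operation of replacing the $k$-th entry of a sequence by zero. Put $\delta_a=\|a'\|_p^p$ and $\delta_b=\|b'\|_p^p$. Then
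$$1<\langle Ma,a\rangle\le\|a\|_2^2+8q^{-\sigma}\|a'\|_2\le\|a\|_2^2+8q^{-\sigma}\delta_a^{1-\sigma}.$$
Since $\theta\log q\ge1$, Lemma 2.2 gives $\delta_a\ll1/q$.

It follows that $(Ma)_k\le1+O(1/q)$ and $\|(Ma)'\|_2\ll q^{-\sigma}$. Since $b_k=(1-\delta_b)^{1/p}\le1-\delta_b/2$,
$$1<\langle Ma,b\rangle\le1-\delta_b/2+O\bigl(q^{-1}+q^{-\sigma}\delta_b^{1-\sigma}\bigr).$$
Thus $q\delta_b\ll1+(q\delta_b)^{1-\sigma}$, and so $\delta_b\ll1/q$.

By (3.1), the pairs in which neither valuation at $\mathfrak p$ equals $k=k(\mathfrak p)$ contribute at most
$$2C_0\langle Ma',b'\rangle\ll C_0\,q^{-2/p}=C_0\,q^{-1-2\theta}.$$
Put $\mathfrak c=\prod_{\mathfrak p\in\mathcal P}\mathfrak p^{k(\mathfrak p)}$. By (2.2), the pairs that are not $\mathfrak c$-centred contribute
$$\ll C_0\sum_{\mathrm N\mathfrak p>z}(\mathrm N\mathfrak p)^{-1-2\theta}\ll C_0\sum_{j\ge1}z^{-2j\theta}\ll C_0e^{-2A}.$$
Choose $A$ so that this contribution is at most $C_0$. Step 1 now gives $\Lambda\le2C_0$, a contradiction. ∎

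From now on $A$ is fixed, so $z^\theta=e^A\ll1$.

## 4. The small primes

For $\mathfrak a,\mathfrak h\in\mathcal S$ define the Ramanujan sum and a weighted normalization of it:
$$c_{\mathfrak a}(\mathfrak h)=\sum_{\mathfrak d\mid(\mathfrak a,\mathfrak h)}\mu(\mathfrak a/\mathfrak d)\,\mathrm N\mathfrak d,\qquad U_\eta(\mathfrak h,\mathfrak a)=\left(\frac V{\mathrm N\mathfrak h\,\varphi(\mathfrak a)}\right)^{1/2}\left(\frac{\mathrm N\mathfrak h}{\mathrm N\mathfrak a}\right)^{\eta}c_{\mathfrak a}(\mathfrak h).$$
Let $\omega(\mathfrak a,\mathfrak b)$ be the number of primes at which $\mathfrak a$ and $\mathfrak b$ have different valuations.

**Proposition 4.1.** *For $\eta,\eta'\in[0,2\theta]$ and finitely supported $x,y:\mathcal S\to\mathbb C$:*

(a) $\|U_\eta x\|_2\ll\|x\|_p$;

(b) $\displaystyle\sum_{\mathfrak a,\mathfrak b,\mathfrak h\in\mathcal S}2^{\omega(\mathfrak a,\mathfrak b)}\bigl|U_\eta(\mathfrak h,\mathfrak a)U_{\eta'}(\mathfrak h,\mathfrak b)x(\mathfrak a)y(\mathfrak b)\bigr|\le e^{O(\sqrt z)}\|x\|_p\|y\|_p.$

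*Proof.* The matrix $U_\eta$ is the tensor product, over the primes $\mathfrak p$ of norm $q\le z$, of the matrices
$$P_\eta(k,i)=q^{\eta(k-i)}P_0(k,i),\qquad P_0(k,i)=\left(\frac{1-1/q}{q^k\varphi(\mathfrak p^i)}\right)^{1/2}c_{\mathfrak p^i}(\mathfrak p^k)\qquad(k,i\ge0).$$
Here $c_{\mathfrak p^i}(\mathfrak p^k)$ equals $\varphi(\mathfrak p^i)$ if $k\ge i$, equals $-q^{i-1}$ if $k=i-1$, and vanishes otherwise. So $|P_0(k,i)|\le q^{-|k-i|/2}$.

The columns of $P_0$ are orthonormal. Indeed, for $j\ge1$, the function $k\mapsto c_{\mathfrak p^j}(\mathfrak p^k)$ has mean $0$ and mean square $\varphi(\mathfrak p^j)$ for the probability weights $(1-1/q)q^{-k}$. For $i<j$, the function $c_{\mathfrak p^i}(\mathfrak p^k)$ is constant on its support.

(a) Let $\lambda=\min(1,\theta\log q)$. As $q\le z$, we have $\lambda\asymp\theta\log q$ and $q^\eta\ll1$. The absolute row and column sums of $P_\eta-P_0$ are at most
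$$2\sum_{m\ge1}q^{-m/2}(q^{\eta m}-1)\ll\lambda q^{-1/2}.$$
So the matrix $E=P_\eta^*P_\eta-I$ satisfies $\|E\|_{2\to2}\ll\lambda q^{-1/2}$. Its diagonal entries are smaller:
$$E_{ii}=\sum_kP_0(k,i)^2\bigl(q^{2\eta(k-i)}-1\bigr)\ll\lambda/q.$$

Let $\|a\|_p=1$ and define $\delta$ as in Lemma 2.2. Split $a$ into one largest entry and the rest. The rest has $\ell^2$ norm at most $\delta^{1/p}\le\delta^{1/2}$. Hence, for some $C\ll1$,
$$\|P_\eta a\|_2^2\le\|a\|_2^2+C\lambda(\delta/q)^{1/2}+C\lambda/q.$$
Either the first two terms on the right sum to at most $1$, or Lemma 2.2 gives $\delta\ll1/q$. In both cases the right side is at most $1+O(\lambda/q)$. Thus
$$\|P_\eta\|_{p\to2}\le1+O\Bigl(\frac{\theta\log q}q\Bigr).$$

We now use the tensorization argument familiar from hypercontractivity. Since $p\le2$, Minkowski's inequality gives, for any two matrices $T_1,T_2$,
$$\|(T_1\otimes T_2)x\|_2\le\|T_1\|_{p\to2}\Bigl\|\,\|(I\otimes T_2)x\|_{\ell^2(\text{second variable})}\Bigr\|_{\ell^p(\text{first variable})}\le\|T_1\|_{p\to2}\|T_2\|_{p\to2}\|x\|_p.$$
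By (2.1), $\|U_\eta\|_{p\to2}\le\exp(O(\theta\log z))\ll1$.

(b) The local matrix $2^{1_{i\ne j}}\sum_k|P_\eta(k,i)P_{\eta'}(k,j)|$ has row and column sums at most $1+O(q^{-1/2})$. Indeed, the term $i=j=k$ is at most $1$, and the other terms total $O(q^{-1/2})$. Now apply Schur's test, using $\sum_{\mathrm N\mathfrak p\le z}(\mathrm N\mathfrak p)^{-1/2}\ll\sqrt z$ and $\|\cdot\|_2\le\|\cdot\|_p$. ∎

## 5. The infinite places

For a fractional ideal $\mathfrak b$, define a signed measure $\Delta_{\mathfrak b}$ on $K_\infty$ by
$$\Delta_{\mathfrak b}(\Phi)=\sum_{\substack{0\ne h\in\mathfrak b\\h\mathfrak b^{-1}\in\mathcal R}}\Phi(h)-\frac V{\mathrm N\mathfrak b}\int\Phi.$$
Call a function $F$ on $K_\infty$ *radial* if $F(y)$ depends only on $|y|=(|y_\tau|)_\tau$. For a radial Schwartz function $F$ and $0\le\eta\le2\theta$, define a Schwartz function on $\mathbb R^r$ by
$$F^{[\eta]}(u)=F(y)\,(\mathrm Ny)^{1/2-\eta},\qquad u=\log|y|.$$
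A tilde denotes the Fourier transform on $\mathbb R^r$. Put $\langle t\rangle=\prod_\tau(1+|t_\tau|)$ and $\beta=9n\theta\le\frac12$. Define the translation-invariant norm
$$\|G\|_H^2=\int_{\mathbb R^r}|\widetilde G(t)|^2\langle t\rangle^{1+\beta}\,dt.$$

**Proposition 5.1.** *For radial Schwartz functions $F,G$ and $\eta,\eta'\in[0,2\theta]$,*
$$\Delta_{\mathfrak b}(FG)\ll(\log z)^{r+\varepsilon}\,(\mathrm N\mathfrak b)^{-1+\eta+\eta'}\,\|F^{[\eta]}\|_H\,\|G^{[\eta']}\|_H.$$

*Proof.* Put $\zeta=\eta+\eta'\le4\theta$. Let $\nu$ be the image of the measure $(\mathrm Ny/\mathrm N\mathfrak b)^{-1+\zeta}\,d\Delta_{\mathfrak b}(y)$ under $y\mapsto\log|y|$. Fix a smooth $\chi\ge0$ supported in $[-1,1]^r$ with $\int\chi^3=1$, and let $\chi_s(u)=\chi(u-s)$. Then
$$\Delta_{\mathfrak b}(FG)=(\mathrm N\mathfrak b)^{-1+\zeta}\int_{\mathbb R^r}\left(\int(\chi_sF^{[\eta]})(\chi_sG^{[\eta']})\,\chi_s\,d\nu\right)ds.\tag{5.1}$$
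We claim that, uniformly in $s$ and $t$,
$$\int\chi_s(u)\,e(t\cdot u)\,d\nu(u)\ll(\log z)^\varepsilon\langle t\rangle^{4n\theta}.\tag{5.2}$$

Put $\rho=e^s$, $Y=\mathrm N\rho/\mathrm N\mathfrak b$ and $\Phi(y)=\chi(\log|y|)\,e(t\cdot\log|y|)\,(\mathrm Ny)^{-1+\zeta}$. The function $\Phi$ is supported in $B(3\cdot\mathbf 1)$, is $O(1)$, and is $O(\langle t\rangle)$-Lipschitz. The left side of (5.2) has modulus $Y^{-1+\zeta}|\Delta_{\mathfrak b}(\Phi(\cdot/\rho))|$.

Take $\kappa=4\theta/\varepsilon\le1/n$. Möbius inversion and Lemma 2.1(b) give
$$\begin{aligned}\Delta_{\mathfrak b}(\Phi(\cdot/\rho))&=\sum_{\mathfrak e\in\mathcal S}\mu(\mathfrak e)\Bigl(\sum_{0\ne h\in\mathfrak{be}}\Phi(h/\rho)-\frac Y{\mathrm N\mathfrak e}\int\Phi\Bigr)\\&\ll Y\Bigl(\frac{\langle t\rangle^n}Y\Bigr)^\kappa\prod_{\mathrm N\mathfrak p\le z}\bigl(1+(\mathrm N\mathfrak p)^{\kappa-1}\bigr)\ll Y\Bigl(\frac{\langle t\rangle^n}Y\Bigr)^\kappa\log z.\end{aligned}$$
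The last step uses $(\mathrm N\mathfrak p)^\kappa=1+O(\kappa\log\mathrm N\mathfrak p)$ and (2.1). By Lemma 2.1(a), the same quantity is also $O(Y)$. Take the geometric mean of the two bounds, giving the first one the weight $\zeta/\kappa\le\varepsilon$. The result is $O(Y^{1-\zeta}\langle t\rangle^{n\zeta}(\log z)^\varepsilon)$, which proves (5.2).

By Fourier inversion, (5.2) and $\langle t+t'\rangle\le\langle t\rangle\langle t'\rangle$, the inner integral in (5.1) is
$$\ll(\log z)^\varepsilon\int\bigl|\widetilde{\chi_sF^{[\eta]}}(t)\bigr|\langle t\rangle^{4n\theta}dt\int\bigl|\widetilde{\chi_sG^{[\eta']}}(t)\bigr|\langle t\rangle^{4n\theta}dt.$$
Since $\int\langle t\rangle^{-1-n\theta}dt\ll(\log z)^r$, Cauchy–Schwarz bounds this by
$$O\bigl((\log z)^{r+\varepsilon}\,\|\chi_sF^{[\eta]}\|_H\,\|\chi_sG^{[\eta']}\|_H\bigr).$$
Finally, for any Schwartz function $G_0$ on $\mathbb R^r$, Plancherel's theorem in $s$ gives
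$$\int\|\chi_sG_0\|_H^2\,ds=\iint|\widetilde{G_0}(t')|^2\,|\widetilde\chi(t-t')|^2\langle t\rangle^{1+\beta}\,dt\,dt'\ll\|G_0\|_H^2.$$
Cauchy–Schwarz in $s$ completes the proof. ∎

On $K_\infty$ we use the Fourier transform $\hat f(y)=\int f(x)\,e(-\operatorname{Tr}(xy))\,dx$. It preserves radial functions.

**Lemma 5.2.** *For $T\ge2$ there is a smooth radial $f$ with $1_{B(\mathbf 1)}\le f\le1_{B((1+2/T)\mathbf 1)}$ such that*
$$\|\hat f^{[\eta]}\|_H^2\ll(\log z)^r\qquad\text{whenever }z\ge T\text{ and }0\le\eta\le2\theta.$$

*Proof.* Let $f=\prod_\tau f_\tau$. Here $f_\tau$ is the indicator of $\{|x_\tau|\le1+1/T\}$ convolved with a fixed smooth radial probability density, rescaled to have support in $\{|x_\tau|\le1/T\}$. The norm factors over the places, so it suffices to treat one place, of degree $d\in\{1,2\}$.

The standard decay of the Fourier transform of an interval or disc gives
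$$|\hat f_\tau(y)|+|\nabla\hat f_\tau(y)|\ll(1+|y|)^{-(d+1)/2}(1+|y|/T)^{-1}.$$
Put $g(u)=\hat f_\tau(e^u)\,e^{d(1/2-\eta)u}$. For $u\le0$ we have $g,g'\ll e^{u/4}$. For $u\ge0$,
$$g(u)\ll e^{-u/2}(1+e^u/T)^{-1},\qquad g'(u)\ll e^{u/2}(1+e^u/T)^{-1}.$$
In particular $\|g\|_2\ll1$. By Plancherel's theorem, uniformly for $0\le\beta\le\frac12$,
$$\int|\widetilde g(t)|^2|t|^{1+\beta}dt\asymp\iint\frac{|g(u+s)-g(u)|^2}{|s|^{2+\beta}}\,ds\,du.$$
The ranges $|s|\ge1$ and $u\le0$ contribute $O(1)$. The remaining range contributes
$$\ll\int_0^\infty\frac{e^{-u}}{(1+e^u/T)^2}\int_{-1}^1\frac{\min(1,s^2e^{2u})}{|s|^{2+\beta}}\,ds\,du\ll\int_0^\infty\frac{e^{\beta u}\,du}{(1+e^u/T)^2}\ll T^\beta\log T.$$
This is $O(\log z)$, because $T\le z$ and $z^\beta\ll1$. ∎

## 6. Proof of Theorem 1

Ideals for which some $\rho_\tau(\mathfrak n)$ vanishes affect only a null set, so we discard them. In this section $\mathfrak m$ and $\mathfrak n$ range over $\mathcal N$.

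Put $\Psi=\Psi_{\mathcal N}$ and $T=\Psi+2$, and take $f$ from Lemma 5.2. Define
$$f_{\mathfrak n}(x)=f(x/\rho(\mathfrak n)),\qquad m_{\mathfrak n}=\varphi(\mathfrak n)\int f_{\mathfrak n}\asymp\varphi(\mathfrak n)\,\mathrm N\rho(\mathfrak n),\qquad\Psi^+=\sum_{\mathfrak n}m_{\mathfrak n}.$$
Then $\Psi^+=\Psi(1+O(1/T))$, so $(\Psi^+)^2=\Psi^2+O(\Psi)$.

### 6.1. The second moment

Let $\iota_{\mathfrak d}$ be the uniform probability measure on the subgroup $\mathfrak d^{-1}/\mathcal O$ of $K/\mathcal O$. Let $\pi_{\mathfrak d}$ be the uniform probability measure on the classes with denominator exactly $\mathfrak d$. Then
$$\iota_{\mathfrak d}*\iota_{\mathfrak e}=\iota_{[\mathfrak d,\mathfrak e]},\qquad\varphi(\mathfrak a)\,\pi_{\mathfrak a}=\sum_{\mathfrak d\mid\mathfrak a}\mu(\mathfrak a/\mathfrak d)\,\mathrm N\mathfrak d\;\iota_{\mathfrak d}.\tag{6.1}$$
In particular $\pi_{\mathfrak{ab}}=\pi_{\mathfrak a}*\pi_{\mathfrak b}$ for coprime $\mathfrak a,\mathfrak b$.

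For a finitely supported signed measure $\varpi$ on $K/\mathcal O$ and a compactly supported function $g$ on $K_\infty$, put
$$\langle\varpi,g\rangle=\sum_{0\ne\gamma\in K}\varpi(\gamma+\mathcal O)\,g(\gamma).$$
Note that $\gamma=0$ is omitted.

We have $0\le Z_{\mathcal N}(x)\le\sum_{\mathfrak n}\sum_{\operatorname{den}\xi=\mathfrak n}f_{\mathfrak n}(x-\xi)$. Square the right side, integrate over $K_\infty/\mathcal O$ and unfold. The pairs with $\xi=\xi'$ contribute $\sum_{\mathfrak n}\varphi(\mathfrak n)\int f_{\mathfrak n}^2\le\Psi^+$. Since all the functions and measures involved are even, we obtain
$$\int Z_{\mathcal N}^2\le\Psi^++\sum_{\mathfrak m,\mathfrak n}\Gamma(\mathfrak m,\mathfrak n),\qquad\Gamma(\mathfrak m,\mathfrak n)=\varphi(\mathfrak m)\varphi(\mathfrak n)\,\langle\pi_{\mathfrak m}*\pi_{\mathfrak n},\,f_{\mathfrak m}*f_{\mathfrak n}\rangle.\tag{6.2}$$

Given $z\ge\max(z_{\min},T)$, we always write
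$$\mathfrak m=\mathfrak{av},\quad\mathfrak n=\mathfrak{bw},\quad\mathfrak l=[\mathfrak v,\mathfrak w]\qquad(\mathfrak a,\mathfrak b\in\mathcal S,\ \ \mathfrak v,\mathfrak w\in\mathcal R),$$
and we define
$$R_z(\mathfrak m,\mathfrak n)=\varphi(\mathfrak m)\varphi(\mathfrak n)\,\langle\pi_{\mathfrak a}*\pi_{\mathfrak b}*\iota_{\mathfrak l},\,f_{\mathfrak m}*f_{\mathfrak n}\rangle-m_{\mathfrak m}m_{\mathfrak n}.$$

**Lemma 6.1.** *Suppose that the sum of $1/\mathrm N\mathfrak p$, over the primes at which $\mathfrak v$ and $\mathfrak w$ have different valuations, is $O(z^{-1/3})$. Then*
$$\Gamma(\mathfrak m,\mathfrak n)=m_{\mathfrak m}m_{\mathfrak n}\bigl(1+O(z^{-1/4})\bigr)+R_z(\mathfrak m,\mathfrak n).$$

*Proof.* Put $g=f_{\mathfrak m}*f_{\mathfrak n}$. Let $\rho^+$ and $\rho^-$ be the coordinatewise maximum and minimum of $\rho(\mathfrak m)$ and $\rho(\mathfrak n)$. Then $g$ is supported in $B(4\rho^+)$ and $g\ll\mathrm N\rho^-$. By Lemma 2.1(a), uniformly in the ideal $\mathfrak d$,
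$$\langle\iota_{\mathfrak d},g\rangle\ll\mathrm N\rho^+\,\mathrm N\rho^-=\mathrm N\rho(\mathfrak m)\,\mathrm N\rho(\mathfrak n).\tag{6.3}$$

Let $\|\varpi\|_*$ be the infimum of $\sum|\lambda_{\mathfrak d}|$ over the finite representations $\varpi=\sum\lambda_{\mathfrak d}\iota_{\mathfrak d}$. By (6.1), this norm is submultiplicative under convolution. For a prime of norm $q$ and $k\ge1$, (6.1) also gives
$$\pi_{\mathfrak p^i}*\pi_{\mathfrak p^k}=\iota_{\mathfrak p^k}+(\iota_{\mathfrak p^k}-\iota_{\mathfrak p^{k-1}})\cdot\begin{cases}(q-1)^{-1}&\text{if }i<k,\\-(q-1)^{-2}&\text{if }i=k.\end{cases}$$
Multiplying over the small primes gives $\|\pi_{\mathfrak a}*\pi_{\mathfrak b}\|_*\le V^{-2}$. Multiplying over the large primes, and using the hypothesis and $\sum_{\mathrm N\mathfrak p>z}(\mathrm N\mathfrak p)^{-2}\ll1/z$, gives $\|\pi_{\mathfrak v}*\pi_{\mathfrak w}-\iota_{\mathfrak l}\|_*\ll z^{-1/3}$. Therefore
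$$\|\pi_{\mathfrak m}*\pi_{\mathfrak n}-\pi_{\mathfrak a}*\pi_{\mathfrak b}*\iota_{\mathfrak l}\|_*\ll z^{-1/3}(\log z)^2\ll z^{-1/4}.$$
The lemma follows from (6.3). ∎

### 6.2. The remainders

**Lemma 6.2.** *We have the absolutely convergent expansion*
$$R_z(\mathfrak m,\mathfrak n)=\varphi(\mathfrak v)\varphi(\mathfrak w)\sum_{\mathfrak h\in\mathcal S}c_{\mathfrak a}(\mathfrak h)\,c_{\mathfrak b}(\mathfrak h)\,\Delta_{\mathfrak{hl}\mathfrak D^{-1}}\bigl(\hat f_{\mathfrak m}\hat f_{\mathfrak n}\bigr).$$

*Proof.* Let $g=f_{\mathfrak m}*f_{\mathfrak n}$ and $\mathfrak d\in\mathcal S$. The lattice dual to $(\mathfrak{dl})^{-1}$ is $\mathfrak{dl}\mathfrak D^{-1}$. With our normalization, Fourier inversion reads $g(0)=\mathrm N\mathfrak D\int\hat g$. So Poisson summation gives
$$\langle\iota_{\mathfrak{dl}},g\rangle-\int g=\sum_{0\ne h\in\mathfrak{dl}\mathfrak D^{-1}}\hat g(h)-\frac1{\mathrm N(\mathfrak{dl}\mathfrak D^{-1})}\int\hat g=\sum_{\mathfrak h\in\mathcal S,\ \mathfrak d\mid\mathfrak h}\Delta_{\mathfrak{hl}\mathfrak D^{-1}}(\hat g).$$
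For the second equality, classify $h$ by the $\mathcal S$-part $\mathfrak h$ of the ideal $h\,\mathfrak l^{-1}\mathfrak D$, and use $V\sum_{\mathfrak h\in\mathcal S,\,\mathfrak d\mid\mathfrak h}1/\mathrm N\mathfrak h=1/\mathrm N\mathfrak d$.

By (6.1),
$$\varphi(\mathfrak a)\varphi(\mathfrak b)\,\pi_{\mathfrak a}*\pi_{\mathfrak b}*\iota_{\mathfrak l}=\sum_{\mathfrak d_1\mid\mathfrak a,\ \mathfrak d_2\mid\mathfrak b}\mu(\mathfrak a/\mathfrak d_1)\,\mu(\mathfrak b/\mathfrak d_2)\,\mathrm N(\mathfrak d_1\mathfrak d_2)\;\iota_{[\mathfrak d_1,\mathfrak d_2]\mathfrak l},$$
and the coefficients sum to $\varphi(\mathfrak a)\varphi(\mathfrak b)$. Apply the previous identity with $\mathfrak d=[\mathfrak d_1,\mathfrak d_2]$ and sum over $\mathfrak d_1,\mathfrak d_2$. ∎

**Proposition 6.3.** *For $z\ge\max(z_{\min},T)$,*
$$\sum_{\mathfrak v,\mathfrak w}\Bigl|\sum_{\mathfrak a,\mathfrak b}R_z(\mathfrak{av},\mathfrak{bw})\Bigr|\ll\Psi\,(\log z)^{2r+1+\varepsilon},\tag{6.4}$$
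$$\sum_{\mathfrak v,\mathfrak w}\ \sum_{\mathfrak a,\mathfrak b}2^{\omega(\mathfrak a,\mathfrak b)}\,|R_z(\mathfrak{av},\mathfrak{bw})|\ll\Psi\,e^{O(\sqrt z)}.\tag{6.5}$$

*Proof.* **The sum over $\mathfrak a,\mathfrak b$.** Fix $\mathfrak v,\mathfrak w$, and hence $\mathfrak l$. For $\mathfrak a$ with $\mathfrak{av}\in\mathcal N$, put
$$D_{\mathfrak a}=\mathrm N\mathfrak l\;\mathrm N\mathfrak a\;\mathrm N\rho(\mathfrak{av}),\qquad\eta(\mathfrak a)=\begin{cases}2\theta&\text{if }D_{\mathfrak a}\le1,\\0&\text{if }D_{\mathfrak a}>1,\end{cases}$$
$$\alpha_{\mathfrak a}=\bigl(\varphi(\mathfrak a)\,\mathrm N\rho(\mathfrak{av})\bigr)^{1/2}D_{\mathfrak a}^{\eta(\mathfrak a)}.$$
Define $\eta'(\mathfrak b)$ and $\alpha'_{\mathfrak b}$ in the same way from $\mathfrak{bw}$.

We have $\hat f_{\mathfrak m}(y)=\mathrm N\rho(\mathfrak m)\,\hat f(\rho(\mathfrak m)y)$. So for $\eta=\eta(\mathfrak a)$ the definitions give
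$$\mathrm N(\mathfrak{hl})^{-1/2+\eta}\,c_{\mathfrak a}(\mathfrak h)\,\hat f_{\mathfrak{av}}^{[\eta]}(u)=(V\,\mathrm N\mathfrak l)^{-1/2}\,U_\eta(\mathfrak h,\mathfrak a)\,\alpha_{\mathfrak a}\,\hat f^{[\eta]}\bigl(u+\log\rho(\mathfrak{av})\bigr).\tag{6.6}$$
Fix $\eta\in\{0,2\theta\}$ and let $F_{\mathfrak h}=\sum_{\eta(\mathfrak a)=\eta}c_{\mathfrak a}(\mathfrak h)\hat f_{\mathfrak{av}}$. Take Fourier transforms in (6.6). Then apply Proposition 4.1(a) for each $t$, followed by Lemma 5.2:
$$\begin{aligned}&\sum_{\mathfrak h}\mathrm N(\mathfrak{hl})^{-1+2\eta}\,\|F_{\mathfrak h}^{[\eta]}\|_H^2\\&\quad=\frac1{V\,\mathrm N\mathfrak l}\int\bigl|\widetilde{\hat f^{[\eta]}}(t)\bigr|^2\langle t\rangle^{1+\beta}\sum_{\mathfrak h}\Bigl|\sum_{\eta(\mathfrak a)=\eta}U_\eta(\mathfrak h,\mathfrak a)\,\alpha_{\mathfrak a}\,e\bigl(t\cdot\log\rho(\mathfrak{av})\bigr)\Bigr|^2dt\\&\quad\ll\frac{(\log z)^{r+1}}{\mathrm N\mathfrak l}\,\|\alpha\|_p^2.\end{aligned}$$
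The same holds for the ideals $\mathfrak b$.

Split the sum over $\mathfrak a,\mathfrak b$ into four parts according to $(\eta(\mathfrak a),\eta'(\mathfrak b))$. Lemma 6.2, Proposition 5.1 and Cauchy–Schwarz in $\mathfrak h$ give
$$\Bigl|\sum_{\mathfrak a,\mathfrak b}R_z(\mathfrak{av},\mathfrak{bw})\Bigr|\ll(\log z)^{2r+1+\varepsilon}\,\Xi(\mathfrak v,\mathfrak w),\qquad\Xi(\mathfrak v,\mathfrak w):=\frac{\varphi(\mathfrak v)\varphi(\mathfrak w)}{\mathrm N\mathfrak l}\,\|\alpha\|_p\|\alpha'\|_p.$$
Alternatively, apply Proposition 5.1, (6.6) and Lemma 5.2 to each term $(\mathfrak a,\mathfrak b,\mathfrak h)$ separately. Then Proposition 4.1(b) gives
$$\sum_{\mathfrak a,\mathfrak b}2^{\omega(\mathfrak a,\mathfrak b)}|R_z(\mathfrak{av},\mathfrak{bw})|\ll e^{O(\sqrt z)}\,\Xi(\mathfrak v,\mathfrak w).$$

**The sum over $\mathfrak v,\mathfrak w$.** It remains to show that $\sum_{\mathfrak v,\mathfrak w}\Xi(\mathfrak v,\mathfrak w)\ll\Psi$. Comparing exponents gives the identity
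$$\frac{\varphi(\mathfrak v)}{(\mathrm N\mathfrak l)^{1/2}}\,\alpha_{\mathfrak a}=\Bigl(\frac{\varphi(\mathfrak v)}{\mathrm N\mathfrak l}\Bigr)^\sigma\bigl(\varphi(\mathfrak{av})\,\mathrm N\rho(\mathfrak{av})\bigr)^{1/p}\Bigl(\frac{\mathrm N\mathfrak a}{\varphi(\mathfrak a)}\Bigr)^\theta D_{\mathfrak a}^{\eta(\mathfrak a)-\theta}.$$
Here $(\mathrm N\mathfrak a/\varphi(\mathfrak a))^\theta\le V^{-\theta}\ll1$. By the choice of $\eta(\mathfrak a)$, the last factor equals $\exp(-A|\log_zD_{\mathfrak a}|)$.

For integers $j\ge0$ define $x_j:\mathcal R\to[0,\infty)$ by
$$x_j(\mathfrak v)^p=\sum_{\mathfrak a}m_{\mathfrak{av}}\exp\Bigl(-pA\,\bigl|j+\log_z\bigl(\mathrm N\mathfrak a\;\mathrm N\rho(\mathfrak{av})\bigr)\bigr|\Bigr).$$
Summing a geometric series shows that $\sum_j\|x_j\|_p^p\ll\Psi$. If $z^j\le\mathrm N\mathfrak l<z^{j+1}$, the identity above gives
$$\Xi(\mathfrak v,\mathfrak w)\ll x_j(\mathfrak v)\,x_j(\mathfrak w)\Bigl(\frac{\varphi(\mathfrak v)\varphi(\mathfrak w)}{(\mathrm N\mathfrak l)^2}\Bigr)^\sigma.$$
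Apply Proposition 3.1 with $X=z^j$ for each $j$. Since $p\le2$ and $\Psi\le z$,
$$\sum_{\mathfrak v,\mathfrak w}\Xi(\mathfrak v,\mathfrak w)\ll\sum_j\|x_j\|_p^2\le\Bigl(\sum_j\|x_j\|_p^p\Bigr)^{2/p}\ll\Psi^{1+2\theta}\ll\Psi.\qquad∎$$

### 6.3. Completion of the proof

For $k\ge0$ put $z_k=2^k\max(z_{\min},T^4)$. Let $\omega_k(\mathfrak m,\mathfrak n)$ count the primes with $z_0<\mathrm N\mathfrak p\le z_k$ at which $\mathfrak m$ and $\mathfrak n$ have different valuations. Define the *level* of $(\mathfrak m,\mathfrak n)$ to be the largest $k\ge1$ with $\omega_k(\mathfrak m,\mathfrak n)>z_k^{2/3}$, or $0$ if there is no such $k$.

For a pair of level $k$, consider the primes of norm greater than $z_k$ at which the valuations differ. The sum of their reciprocal norms is at most $\sum_{j>k}z_j^{2/3}/z_{j-1}\ll z_k^{-1/3}$. So Lemma 6.1 applies with $z=z_k$. Since $z_k^{-1/4}\le1/T$, (6.2) becomes
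$$\int Z_{\mathcal N}^2\le\Psi^2+O(\Psi)+\sum_{k\ge0}\ \sum_{(\mathfrak m,\mathfrak n)\text{ of level }k}R_{z_k}(\mathfrak m,\mathfrak n).$$

Whether a pair has level $0$ depends only on its parts $\mathfrak v,\mathfrak w$ for the threshold $z_0$. By (6.4), the pairs of level $0$ therefore contribute $O(\Psi(\log z_0)^{2r+1+\varepsilon})$.

A pair of level $k\ge1$ has $\omega(\mathfrak a,\mathfrak b)>z_k^{2/3}$ for the threshold $z_k$. By (6.5), all these pairs contribute
$$\ll\Psi\sum_{k\ge1}2^{-z_k^{2/3}}e^{O(\sqrt{z_k})}\ll\Psi.$$
The variance equals $\int Z_{\mathcal N}^2-\Psi^2$, and $\log z_0\ll\log(\Psi+2)$. Theorem 1 follows. ∎

## 7. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* If $\Psi(Q)$ is bounded, the total number of approximations has finite integral, so it is finite almost everywhere.

Suppose $\Psi(Q)\to\infty$. We use the classical dyadic argument (compare [Ha, Lemma 1.5]), allowing for individual terms that are large. List the ideals in order of nondecreasing norm, and call $\Psi_{\mathcal N}$ the *mass* of $\mathcal N$.

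For $J\ge1$, take the longest initial segment of mass at most $2^J$. Divide it from left to right into blocks. Each block is either a single ideal of mass greater than $1$, or a longest possible run of mass at most $1$. Two consecutive blocks have total mass greater than $1$, so there are at most $2^{J+2}$ blocks. Add empty blocks to make exactly $2^{J+2}$.

Let $\mathcal I$ range over the unions of dyadic intervals of blocks. Each ideal lies in at most $J+3$ of these sets. By Theorem 1,
$$\int\sum_{\mathcal I}(Z_{\mathcal I}-\Psi_{\mathcal I})^2\ll2^JJ^{2r+2+\varepsilon}.$$
By Markov's inequality and the Borel–Cantelli lemma, for almost every $x$ and all large $J$,
$$\sum_{\mathcal I}(Z_{\mathcal I}(x)-\Psi_{\mathcal I})^2\le2^JJ^{2r+3+2\varepsilon}.$$
An initial union of blocks $\mathcal N$ is a disjoint union of at most $J+3$ of the sets $\mathcal I$. So Cauchy–Schwarz gives
$$Z_{\mathcal N}(x)-\Psi_{\mathcal N}\ll2^{J/2}J^{r+2+\varepsilon}.$$

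Any other initial segment of mass at most $2^J$ lies between two such unions whose masses differ by at most $1$. As $Z_{\mathcal N}$ is monotone in $\mathcal N$, the bound holds for that segment too. Take the least $J$ with $2^J\ge\Psi(Q)$, and let $\varepsilon$ run through a sequence tending to $0$. ∎

For Corollary 3 we use the Mass Transference Principle of Beresnevich and Velani [BV, Theorem 2] in the following form. *Let $0<s\le2$, and take a sequence of discs in $\mathbb C$ with centres $x_i$ and radii $r_i\to0$. If almost every point lies in infinitely many of the discs with centres $x_i$ and radii $r_i^{s/2}$, then the set of points lying in infinitely many of the original discs has full $\mathcal H^s$-measure.*

*Proof of Corollary 3.* An element $\xi\in K$ can be written as $a/q$ with $a\in\mathcal O$ exactly when $q\in\operatorname{den}\xi$. The pair $(a,q)$ is coprime exactly when $q$ generates $\operatorname{den}\xi$.

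For $W(\psi)$, let $\rho(\mathfrak n)=\max_{0\ne q\in\mathfrak n}\psi(q)$. For $W'(\psi)$, let $\rho(\mathfrak n)$ be the maximum of $\psi$ over the generators of $\mathfrak n$, or $0$ if $\mathfrak n$ is not principal. In both cases $\rho(\mathfrak n)\to0$ as $\mathrm N\mathfrak n\to\infty$. Since $\mathcal O^\times$ is finite, the series in the corollary converges if and only if $\sum_{\mathfrak n}\varphi(\mathfrak n)\rho(\mathfrak n)^s$ does.

Because $\psi\to0$, infinitely many solutions $(a,q)$ for a point $x\notin K$ give infinitely many distinct values $a/q$. So, outside the countable set $K$, the set in question is the set of points with infinitely many approximations for $\rho$.

If the series converges, the natural cover by discs shows that this set is $\mathcal H^s$-null in each fundamental domain of $\mathcal O$, and hence in $\mathbb C$.

If it diverges, apply Theorem 2 to $\rho^{s/2}$. Almost every point then lies in infinitely many of the discs with centre $\xi$ and radius $\rho(\operatorname{den}\xi)^{s/2}>0$. Keep only the $\xi$ with $|\xi|\le\mathrm N(\operatorname{den}\xi)$. This discards only finitely many discs through any given point, and the remaining discs form a sequence with radii tending to $0$. The Mass Transference Principle completes the proof. ∎
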